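\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\BA}{\mathbb A}
\newcommand{\BV}{\mathbb V}
\newcommand{\BL}{\mathbb L}
\newcommand{\BT}{\mathbb T}
\newcommand{\CO}{\mathcal O}
\newcommand{\CC}{\mathcal C}
\newcommand{\CK}{\mathcal K}
\newcommand{\CP}{\mathcal P}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CR}{\mathcal R}
\newcommand{\CW}{\mathcal W}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fS}{\mathfrak S}
\newcommand{\sG}{\mathscr G}
\newcommand{\sW}{\mathscr W}
\newcommand{\GL}{\mathrm{GL}}
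\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\WD}{\mathrm{WD}}
\newcommand{\JL}{\mathrm{JL}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\et}{\text{\rm\'et}}
\newcommand{\pet}{\text{\rm pro\'et}}
\newcommand{\Bdr}{\mathrm B_{\mathrm{dR}}^+}
\newcommand{\Drig}{D_{\mathrm{rig}}}
\newcommand{\wot}{\widehat\otimes}

\title[De Rham representations in the Drinfeld tower]{De Rham representations of discrete series type in the cohomology of the Drinfeld tower for $\GL_n(F)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By work of Colmez, Dospinescu and Nizio{\l}, and of Vanhaecke, the $p$-adic \'etale cohomology of the coverings of Drinfeld's half-plane over $\Qp$ contains the irreducible two-dimensional de Rham representations of cuspidal or special type. We prove the corresponding statement in every dimension $n$ and over every $p$-adic field $F$, for $p\geqslant 2n+2$. Every absolutely irreducible de Rham representation of dimension $n$ with regular weights, whose Weil--Deligne representation is the parameter of a discrete series, embeds in the middle cohomology of the Drinfeld tower for $\GL_n(F)$ with coefficients in an algebraic local system. There is no condition on the reduction modulo $p$, on the size of the weights or on the Hodge filtration. In particular, irreducible semistable representations with maximal monodromy occur on Drinfeld's space itself.
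\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $p$ be a prime, $F$ a finite extension of $\Qp$ and $n\geqslant2$ an integer. Write $\sG_F\supset\sW_F\supset I_F$ for the Galois, Weil and inertia groups of $F$. Coefficients are taken in a finite extension $L$ of $\Qp$, enlarged whenever necessary, with ring of integers $\CO$, uniformizer $\varpi$ and residue field $k$. The cyclotomic character $\varepsilon$ has Hodge--Tate weight $1$.

For $\ell\neq p$, the $\ell$-adic cohomology of the Drinfeld tower realizes the Langlands parameters of all discrete series of $\GL_n(F)$ (\cite{Har}, \cite{HT}, \cite{Dat}). A $p$-adic parameter carries in addition a Hodge filtration, which moves in a flag variety. If the tower is to realize a $p$-adic Langlands correspondence beyond $\GL_2(\Qp)$, its $p$-adic cohomology has to contain all these parameters. We show that it contains the irreducible ones.

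\subsection{The coverings of Drinfeld's space and their local systems}

Let $C$ be the completion of $\bar F$, and $\breve F\subset C$ the completed maximal unramified extension. Let $D$ be the division algebra of invariant $1/n$ over $F$. Put $U_0=\CO_D^\times$ and $U_m=1+\varpi_D^m\CO_D$ for $m\geqslant1$. The generic fibre of the moduli space of special formal $\CO_D$-modules is $\breve M_0=\Omega\times\Z$, where $\Omega$ is the complement of the $F$-rational hyperplanes in $\mathbb P^{n-1}_{\breve F}$ (\cite{Dr}, \cite{RZ}). Level structures give coverings $\breve M_m\to\breve M_0$ with group $U_0/U_m$. We write $M_m$ for the part of $\breve M_m$ above $\Omega\times\{0\}$. The groups $\GL_n(F)$ and $\sW_F$ act on $\breve M_{m,C}$. Each permutes $\Z$ transitively, and the stabilizer of $M_{m,C}$ in $\sW_F$ is $I_F$.

Let $\xi$ be an irreducible algebraic $L$-representation of $\mathrm{Res}_{F/\Qp}D^\times$. An $\CO_D^\times$-stable lattice in $\xi$ defines an equivariant $\CO$-local system $\BV_\xi^+$ on $\breve M_m$. We put
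\[
H^i_{\et}(\breve M_{m,C},\BV_\xi)=H^i_{\pet}(\breve M_{m,C},\BV_\xi^+)[1/p].
\]
The $\BV_\xi$ are the irreducible summands of tensor constructions on the Tate module of the universal formal module. For $n=2$ and $F=\Qp$ they are, up to twist, the symmetric powers studied in \cite{Van}.

\subsection{\'Etale cohomology and Galois representations}

\subsubsection{De Rham representations and associated objects}

Let $V$ be a de Rham $L$-representation of $\sG_F$ of dimension $n$. It is \emph{regular} if it has $n$ distinct Hodge--Tate weights at each embedding $\sigma\colon F\to L$. We call $V$ \emph{discrete} if it is regular and
\[
\WD(V)\cong\mathrm{Sp}_r(\tau),\qquad \tau\text{ absolutely irreducible of dimension }c,\qquad n=rc.
\]
Thus $\WD(V)$ is the parameter of an essentially square-integrable representation of $\GL_n(F)$. We denote by $\JL(V)$ its transfer to $D^\times$. We call $V$ \emph{cuspidal} if $r=1$ and \emph{special} if $r>1$.

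\subsubsection{Main result}

\begin{theo}\label{main}
Assume $p\geqslant2n+2$. Let $V$ be an absolutely irreducible discrete representation of $\sG_F$ of dimension $n$, and let $m$ be such that $\JL(V)$ is trivial on $U_m$. There is an algebraic representation $\xi$, depending only on the Hodge--Tate weights of $V$, such that
\[
\Hom_{\sW_F}\big(V,\ H^{n-1}_{\et}(\breve M_{m,C},\BV_\xi)\big)\neq0.
\]
\end{theo}

The case $m=0$ reads as follows.

\begin{coro}
Assume $p\geqslant2n+2$. Every absolutely irreducible regular semistable representation of $\sG_F$ of dimension $n$ with $N^{n-1}\neq0$ embeds in $H^{n-1}_{\et}(\Omega_C\times\Z,\BV_\xi)$ for some $\xi$.
\end{coro}

\begin{rema}\
\begin{itemize}
\item For $n=2$ and $F=\Qp$, the theorem is due to Colmez, Dospinescu and Nizio{\l} \cite{CDN} in weights $\{0,1\}$, and to Vanhaecke \cite{Van} in all weights. Their proofs use the $p$-adic Langlands correspondence for $\GL_2(\Qp)$.
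\item In higher dimension, the \'etale cohomology of $\Omega$ with constant coefficients is computed in \cite{CDN2}, and the Galois action on it is by characters. For the de Rham and Hyodo--Kato cohomology of the tower, see \cite{DN}. Uniformization relates the tower to automorphic Galois representations (\cite{Sch18}, \cite{Liu}). These are countable in number, whereas the theorem concerns all Hodge filtrations.
\item For $\GL_2(\Qp)$, the papers \cite{CDN} and \cite{Van} also identify the multiplicity space and address the converse. I do neither here. The bound on $p$ comes from the global arguments.
\end{itemize}
\end{rema}

The proof has three steps.
\begin{itemize}
\item We realize $V$, exactly and up to an unramified twist, as the component at one $p$-adic place of a polarized global representation $\rho_x$. At many auxiliary $p$-adic places $\rho_x$ is ordinary, with $p$-adic weights. Letting these weights vary gives enough room to apply Ramakrishna's method \cite{Ram} with $V$ held fixed.
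\item We show that $x$ lies in the Zariski closure of automorphic points having the weights and the type of $V$.
\item The corresponding classes live on Shimura varieties that are all uniformized by the same $\breve M_m$. Hida theory at the auxiliary places puts $V$ in their completed cohomology. A Hodge--Tate argument shows that a subrepresentation with $n$ distinct weights survives pull-back to $\breve M_m$.
\end{itemize}

\subsubsection{The special case}

When $N\neq0$, the lifting theorems of \cite{BLGGT} do not apply in the second step. Instead we approximate $V$ by potentially crystalline representations of growing weights and pass to the limit on an eigenvariety. The limiting eigenvector is locally algebraic for two different reasons. Along the roots inside the blocks of $\mathrm{Sp}_r(\tau)$, algebraicity is a closed condition. Along the other roots, it follows from the absence of companion points. The passage from crystalline to trianguline points, and the use of companion points, follow Breuil, Hellmann and Schraen \cite{BHS}. The approximation rests on a cup product calculation of Greenberg--Stevens and Colmez type; compare \cite{Ding}.

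\subsection{Families of crystalline representations}

Both cases need the following local input. It was raised as a question in \cite{BLGGT}; see \cite{BLL} for a recent case and a survey of earlier ones.

\begin{prop}\label{pd}
Every potentially crystalline representation of the Galois group of a finite extension of $\Qp$ is potentially diagonalizable.
\end{prop}

We join the Kisin module \cite{Kis06} of the representation to a diagonal one, using Levin's local models \cite{Lev}. The intermediate modules need not be crystalline, because their $\Bdr$-lattices need not come from filtrations. Colmez's theorem \cite{Col} that $\bar\Q_p$ is dense in $\Bdr$ lets us correct this after a finite extension.

\subsection{Plan of the article}

Part 1 is local and holds for all $p$. Section \ref{s:cris} proves Proposition \ref{pd}, and Section \ref{s:disc} approximates discrete representations. In Part 2, Section \ref{s:glob} constructs the global family. Sections \ref{s:cusp} and \ref{s:spe} prove the density of automorphic points. Section \ref{s:unif} treats uniformization, and Section \ref{s:end} finishes the proof.

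\part{Families of de Rham representations}

\section{Crystalline representations}\label{s:cris}

Let $K/\Qp$ be finite, with residue field $\kappa$ and uniformizer $\pi$, and let $P(u)$ be the Eisenstein polynomial of $\pi$. Embed $\fS=W(\kappa)[[u]]$ in $\mathrm A_{\inf}$ by $u\mapsto[\pi^\flat]$, and put $z=u-\pi$. Tensor products are over $\Z_p$ or $\Qp$, and $L$ contains all embeddings of $K$.

Potential diagonalizability is insensitive to finite extensions of $K$, to Tate twists, to duality and to the choice of lattice \cite[\S1.4]{BLGGT}. So we take $\rho$ crystalline with trivial reduction, and with filtration jumps $\mu=(\mu_\sigma)_{\sigma\colon K\to L}$, where each $\mu_\sigma$ is a non-increasing tuple in $[0,h]$.

\subsection{Kisin modules}

A matrix $A\in M_n(\fS\otimes\CO)$ has \emph{type $\mu$} if $P^hA^{-1}$ is integral and $A$ has elementary divisors $z^\mu$ over $(K\otimes L)[[z]]$. Put $b=A(0)$ and
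\[
\Xi=\lim_j\ A\,\varphi(A)\cdots\varphi^j(A)\,\big(b\,\varphi(b)\cdots\varphi^j(b)\big)^{-1}.
\]
Consecutive terms agree modulo $u^{p^j}$, and their denominators grow at most exponentially in $j$. So the limit exists on the open unit disc, and
\begin{equation}\label{dwork}
A\varphi(\Xi)=\Xi b.
\end{equation}
In the same way $\lambda^h\Xi^{-1}$ is holomorphic, where $\lambda=\prod_{j\geqslant0}\varphi^j(P/P(0))$. In particular $\varphi(\Xi)$ is invertible at $z=0$.

We call $A$ \emph{crystalline} if the rows of $\Xi$ span a lattice $(K\otimes L)[[z]]^nz^\mu g$ with $g\in\GL_n(K\otimes L)$ constant. Then $(b,g)$ defines a filtered $\varphi$-module. Diagonal matrices are crystalline. By Kisin's construction \cite[\S\S1.2, 2.1]{Kis06}, the matrix of Frobenius on the Kisin module of $\rho$ is crystalline of type $\mu$, and it gives back $D_{\mathrm{cris}}(\rho)$.

\begin{lemm}\label{diag}
After enlarging $K$ and $L$, there are matrices $A_0\equiv A_1 \pmod\varpi$ of type $\mu$, with $A_1$ diagonal, and $A_0$ crystalline with filtered module $D_{\mathrm{cris}}(\rho)$.
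\end{lemm}

\begin{proof}
Let $A$ be the matrix of the Kisin module. Since $\bar\rho$ is trivial, $\bar A=Y\varphi(Y)^{-1}$ with $Y\in\GL_n(\kappa((u))\otimes k)$. By the Iwasawa decomposition, we may choose the basis so that $Y$ is upper triangular with powers of $u$ on the diagonal. Then so is $\bar A$. Conjugate $A$ by $\mathrm{diag}(\varpi^{(n-1)/n},\dots,\varpi^{1/n},1)$. Over the enlarged field we get an integral matrix $A_0$ with the same filtered module and with diagonal reduction $u^a$.

Work in one factor $\CO[[u]]$ of $\fS\otimes\CO$, and let $\sigma$ run over the embeddings belonging to it. Each $i\times i$ minor of $A_0$ is divisible by $\prod_\sigma(u-\sigma\pi)^{\mu_{\sigma,n}+\dots+\mu_{\sigma,n-i+1}}$, with unit quotient for $i=n$. Hence $a$ is majorized by $\sum_\sigma\mu_\sigma$. So
\[
a=\sum_{w\in S_n}c_w\,w\Big(\sum_\sigma\mu_\sigma\Big),\qquad c_w\in\Q_{\geqslant0},\quad\sum_w c_w=1.
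\]
Let $e$ be a common denominator of the $c_w$ for all factors. Replace $K$ by $K(\pi^{1/e})$ and $A_0(u)$ by $A_0(u^e)$. Each $\sigma$ has $e$ extensions $\sigma'$. Assign the permutation $w$ to $ec_w$ of them, and put $A_1=\prod_{\sigma'}(u-\sigma'\pi^{1/e})^{w(\sigma')\mu_\sigma}$. Both matrices reduce to $u^{ea}$.
\end{proof}

\begin{lemm}\label{path}
There are a complete Noetherian local $\CO$-algebra $\mathcal A$ with residue field $k$, a matrix $A\in M_n(\fS\wot\mathcal A)$ with $P^hA^{-1}$ integral, and a connected reduced affinoid $\mathrm{Sp}\,S$ in the generic fibre of $\mathcal A$, such that:
\begin{enumerate}
\item $A(x_i)=A_i$ at two distinct $L$-points $x_0,x_1$ of $\mathrm{Sp}\,S$;
\item $A=g_1z^\mu g_2$ with $g_1,g_2\in\GL_n((K\otimes S)[[z]])$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $M(\mu)$ be the flat closure over $\CO$ of the variety of lattices of type $\mu$. It is normal with reduced special fibre, by the main theorem of \cite{Lev}. The row lattices of $A_0$ and $A_1$ are $\CO$-points $x_0',x_1'$ of $M(\mu)$ with the same reduction. Let $\mathcal A_0$ be the completed local ring there, a normal domain. Let $A^u$ be a basis of the universal lattice lifting $\bar A_0$. Then $A_i=\gamma_iA^u(x_i')$ with $\gamma_i\equiv1\pmod\varpi$. Put
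\[
\mathcal A=\mathcal A_0[[y]],\qquad A=\big(\gamma_0+y(\gamma_1-\gamma_0)/\varpi\big)A^u,\qquad x_0=(x_0',0),\quad x_1=(x_1',\varpi).
\]
The points $x_0',x_1'$ lie in one translate of the big cell of the open orbit, and the orbit map has a section over that cell. So (2) holds after inverting some $f\in\mathcal A[1/p]$ which vanishes at neither point. The locus $f\neq0$ in the normal connected rigid generic fibre is connected. It is an increasing union of affinoids, so $x_0$ and $x_1$ lie in one connected component of one of them.
\end{proof}

\subsection{Periods}

Define $b$ and $\Xi$ over $S$ as above. By \eqref{dwork} and (2), the rows of $\Xi$ span $(K\otimes S)[[z]]^nz^\mu g$ for some $g\in\GL_n((K\otimes S)[[z]])$.

We may assume that $g(x_0)$ and $g(x_1)$ are constant in $z$. Indeed, the matrices preserving the row lattice of $z^\mu$ form a ring defined by divisibility of entries by powers of $z$. This ring is stable under taking constant terms. Since $A_i$ is crystalline, it therefore contains $h_i=g(x_i)\,(g(x_i)\bmod z)^{-1}$. Choose $e_0,e_1\in S$ with $e_i(x_j)=\delta_{ij}$, and multiply $g$ on the left by the inverse of $1+\sum e_i(h_i-1)$.

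Write $B=\mathrm B_{\max}^+$ and
\[
\Lambda=(\Bdr\wot S)^n\,t^\mu g.
\]

\begin{lemm}\label{period}
There is $Q\in M_n(B\wot S)$ with $\varphi(Q)=Qb$ and $t^hQ^{-1}\in M_n(B\wot S)$, whose rows span $\Lambda$.
\end{lemm}

\begin{proof}
\'Etale $\varphi$-modules over $W(C^\flat)\otimes\mathcal A/\mathfrak m^j$ are trivial. So there is $Z\in\GL_n(W(C^\flat)\wot\mathcal A)$ with $\varphi(Z)=ZA$.

The entries of $Z$ lie in $\mathrm A_{\inf}\wot\mathcal A$. Suppose this holds modulo $\mathfrak m^j$. Modulo $\mathfrak m^{j+1}$, the matrix $Z$ differs from an integral one by a matrix $Z_1$ over $C^\flat\otimes\mathfrak m^j/\mathfrak m^{j+1}$, and $\varphi(Z_1)-Z_1\bar A$ is integral. Hence $|Z_1|^p\leqslant\max(|Z_1|,1)$, so $|Z_1|\leqslant1$.

Let $\mathfrak t\in\mathrm A_{\inf}$ be nonzero modulo $p$ with $\varphi(\mathfrak t)=P\mathfrak t$. The same argument, for the transpose of $P^hA^{-1}$, shows that $\mathfrak t^hZ^{-1}$ is integral. Now $\varphi(\mathfrak t\lambda)=P(0)\mathfrak t\lambda$, and $\lambda$ has a simple zero in $\Bdr$. Therefore $\mathfrak t\lambda\in W(\bar\kappa)[1/p]^\times\cdot t$, and $\mathfrak t$ is a unit in $\Bdr$. Take $Q=Z\Xi$.
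\end{proof}

\subsection{Proof of Proposition \ref{pd}}

Choose a continuous $\Qp$-linear section $s$ of the surjection of Banach spaces
\[
t^{-h}B^{\varphi=p^h}\longrightarrow t^{-h}\Bdr/\Bdr.
\]
On the Banach module $(\Bdr/t^h\wot S)^n$ put $\mathrm{pr}(y)=s(yQ^{-1})Q$. This map is continuous and kills $\Lambda$, and $\mathrm{pr}(y)-y\in\Lambda$. So it is an idempotent whose kernel is the image of $\Lambda$.

By \cite{Col}, $\bar K$ is dense in $\Bdr/t^h$. Hence there are a finite extension $K'/K$ and $g'\in\GL_n(K'\otimes S)$ such that $g'^{-1}g\equiv1+\beta\pmod{t^h}$, with $\beta$ as small as we wish. Adding $\sum e_i\,(g(x_i)-g'(x_i))$, we may assume $g'(x_i)=g(x_i)$. The lattice $\Lambda'=(\Bdr\wot S)^nt^\mu g'$ comes from a filtration of type $\mu$ defined over $K'$.

Let $q$ be a row of $Q$ and $y\in\operatorname{im}(\mathrm{pr})$. Then $q+y$ lies in $\Lambda'$ if and only if
\[
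y=-\mathrm{pr}\big((q+y)\beta\big).
\]
For small $\beta$, a Neumann series gives a small solution $y$. Let $H$ be the matrix with rows $s(yQ^{-1})$, and put $Q'=(1+H)Q$. Then $\varphi(Q')=Q'b$, and the rows of $Q'$ lie in $\Lambda'$.

The lattices $\Lambda$ and $\Lambda'$ have the same determinant. So at each point $x$ the $\varphi$-invariant element $\det(1+H)$ lies in $\Bdr\otimes L_x$, and hence in $L_x$. As $S$ is reduced, $\det(1+H)\in S$. It is close to $1$, hence a unit. Thus $Q'$ is invertible over $(B\wot S)[1/t]$ and its rows span $\Lambda'$.

It follows that at each $x$ the solutions of $\varphi(q)=qb$, $q\in\Lambda'_x$, form the space $L_x^nQ'(x)$. This space is a crystalline representation of $\sG_{K'}$, dual to the one with filtered module $(b(x),g'(x))$. For $\gamma\in\sG_{K'}$, the matrix $\varrho(\gamma)=Q'\gamma(Q')^{-1}$ has entries in $L_x$ at every $x$. We obtain a continuous homomorphism
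\[
\varrho\colon\sG_{K'}\longrightarrow\GL_n(S).
\]
All its specializations are crystalline of type $\mu$. At $x_0$ it is isomorphic to $\rho|_{\sG_{K'}}$, and at $x_1$ to a sum of characters.

After enlarging $K'$, the image of $\varrho$ lies in $1+pM_n(S^\circ)$. So $\mathrm{Sp}\,S$ maps to the space of crystalline lifts of type $\mu$ of the trivial representation. This space is smooth \cite[Theorem 3.3.8]{Kis08}, and $\mathrm{Sp}\,S$ is geometrically connected. Hence $x_0$ and $x_1$ land on the same geometrically irreducible component. \qed

\section{Discrete representations}\label{s:disc}

Let $\CR$ be the Robba ring of $F$ with coefficients in $L$, and let $V$ be discrete with $\WD(V)=\mathrm{Sp}_r(\tau)$. By \cite{Ber}, the subspaces $\ker N^i$ define saturated submodules
\[
D_1\subset\dots\subset D_r=\Drig(V).
\]
The quotients $\Delta_i=D_i/D_{i-1}$ have rank $c$, and $\WD(\Delta_i)\cong\WD(\Delta_{i+1}(1))$. We call $V$ \emph{non-critical} if, at every embedding, each weight of $\Delta_i$ exceeds each weight of $\Delta_{i+1}$.

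\begin{lemm}\label{open}
Let $\CC$ be an irreducible component, containing $V$, of the generic fibre of a potentially semistable lifting ring of fixed weights and inertial type. The non-critical discrete points contain a dense Zariski open subset of $\CC$.
\end{lemm}

\begin{proof}
The filtered $(\varphi,N)$-modules form a family of vector bundles on $\CC$, by \cite{Kis08}. As the inertial type is fixed, being discrete is the open condition $N^{r-1}\neq0$. Being non-critical says that the Hodge flags are transverse to the $\ker N^i$. This is open, and dense in the flag variety. The lifting ring is formally smooth over the moduli of filtered modules \cite[Proposition 3.3.1]{Kis08}, so the condition holds generically on $\CC$.
\end{proof}

\begin{prop}\label{approx}
Let $\rho\colon\sG_F\to\GL_n(\CO)$ be discrete and non-critical. There are representations $\rho_j\to\rho$, with the determinant of $\rho$, such that:
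\begin{enumerate}
\item $\rho_j$ is crystalline over every extension of $F$ over which $\rho$ is semistable;
\item $\Drig(\rho_j)$ has a filtration with graded pieces $\Delta_i\otimes\chi_{i,j}$. The $\chi_{i,j}$ are crystalline characters of $F^\times$ tending to $1$, of parallel weight $(p-1)p^j(r+1-2i)$.
\end{enumerate}
\end{prop}

\begin{proof}
We construct by induction a family $\mathcal D_i$ over a neighbourhood $B_i$ of the trivial point in the space of $i$-tuples of characters of $\CO_F^\times$. It specializes to $D_i$, and its graded pieces are the twists of $\Delta_1,\dots,\Delta_i$ by extensions to $F^\times$ of the universal characters. The case $i=1$ is clear.

Put $M=D_i\otimes\Delta_{i+1}^\vee$, and let $\alpha\in H^1(M)$ be the class of $D_{i+1}$. The group $H^2(M)$ is dual to $\Hom(D_i,\Delta_{i+1}(1))$. On Weil--Deligne representations this Hom is a line, whose elements factor through $\Delta_i$. By non-criticality they respect the filtrations. So $H^2(M)$ is a line, and we get a map $M\to\CR(\varepsilon)$ which is an isomorphism on $H^2$.

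The image $\bar\alpha$ of $\alpha$ in $H^1(\CR(\varepsilon))=F^\times\wot L$ is not crystalline. Indeed, its monodromy is the trace of the composite of two isomorphisms of irreducible representations,
\[
\WD(\Delta_{i+1}(1))\xrightarrow{N}\WD(\Delta_i)\longrightarrow\WD(\Delta_{i+1}(1)),
\]
and this composite is a nonzero scalar. By local class field theory $\bar\alpha\cup\mathrm{val}\neq0$, where $\mathrm{val}\in H^1(\CR)$ is the unramified class. Hence $\alpha\cup\mathrm{val}\neq0$.

Let $\chi$ be the universal character of $F^\times$ on a neighbourhood $B'$ of $1$. By \cite[Theorem 4.4.5]{KPX}, near the base point of $B_i\times B'$, the cohomology of $\mathcal D_i\otimes(\Delta_{i+1}\otimes\chi)^\vee$ is computed by a complex $P^0\to P^1\to P^2$ of finite free modules, compatibly with base change. We take it minimal, so $P^2$ has rank one. Extend $\alpha$ to a section of $P^1$, and let $f$ be its image in $P^2$. Then $f$ vanishes at the base point, and its derivative along unramified twists of $\chi$ is $\pm\alpha\cup\mathrm{val}\neq0$. So $\{f=0\}$ projects isomorphically, near the base point, onto a neighbourhood $B_{i+1}$. On it our section is a cocycle, which defines $\mathcal D_{i+1}$.

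Near the base point, $\mathcal D_r$ comes from a family of Galois representations \cite[Theorem 0.2]{KL}. Specialize it at the algebraic characters with the weights in (2), for large $j$. The blocks have decreasing weights, so the specializations are de Rham. They have the inertial type of $\rho$. Their monodromy vanishes, because the Frobenius slopes of distinct blocks are far apart. Finally, an unramified twist tending to $1$ corrects the determinant.
\end{proof}

\part{Cohomology of the Drinfeld tower}

From now on $p\geqslant2n+2$, and $V$ is as in Theorem \ref{main}. Put $\mathsf f=[F:\Qp]\,n(n-1)/2$. We use the group $\mathcal G_n=(\GL_n\times\GL_1)\rtimes\{1,\jmath\}$ and its multiplier $\nu$, as in \cite[\S2.1]{CHT}.

\section{Globalization}\label{s:glob}

\subsection{The residual representation}

Choose $\CK=\Q(\sqrt{-\ell})$, with $\ell>3$ a prime congruent to $3$ modulo $4$, in which $p$ splits as $\mathfrak u\bar{\mathfrak u}$. A power of a canonical Hecke character of $\CK$ gives a character $\chi$ of $\sG_\CK$, unramified at $\mathfrak u$, with $\chi\chi^c=\varepsilon^{1-n}$. Fix an integer $s_1$ with $(n-1)s_1>n^2+\mathsf f$.

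\begin{lemm}\label{resid}
There are a CM field $E=E^+\CK$, a representation $\bar\rho\colon\sG_{E^+}\to\mathcal G_n(k)$ with multiplier $\bar\varepsilon^{1-n}\delta_{E/E^+}^n$, and a lift $d$ of $\det\bar\rho|_{\sG_E}$ with $dd^c=\varepsilon^{n(1-n)}$, such that:
\begin{enumerate}
\item $[E^+:\Q]$ is even, $E/E^+$ is unramified at all finite places, and $\bar\rho$ and $d$ are unramified outside $p$;
\item $(\ad\,\bar\rho,\bar\varepsilon)(\sG_E)=\mathrm{PGL}_n(k)\times\mathbb F_p^\times$;
\item the places of $E$ above $\mathfrak u$ form a set $S_0\sqcup S_1$ with $|S_1|=s_1|S_0|$;
\item for $v\in S_0$, we have $E_v=F$, and $\bar\rho_v$ has a lift $V_v$ of determinant $d_v$ which is an unramified twist of $V$ or of $V^\vee$; for some $v_0$ it is a twist of $V$;
\item for $v\in S_1$, we have $E_v=\Qp$, $\bar\rho_v$ is a sum of $n$ distinct unramified characters, and $d_v$ is unramified.
\end{enumerate}
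\end{lemm}

\begin{proof}
Let $\CK'$ be the Galois closure of the field cut out by $\bar\chi$ and $\bar\varepsilon$. Choose a totally real field $F_1$, linearly disjoint from $\CK'$, whose $p$-adic completions are $F$ and $s_1$ copies of $\Qp$.

By \cite[Proposition 3.2]{Cal}, any finite group is a Galois group over some finite extension of $F_1$, with prescribed local homomorphisms at finitely many places. These places split completely in the extension, and the whole construction is linearly disjoint from a given field. Apply this to $\GL_n(k)\rtimes\{1,\jmath\}$, avoiding $\CK'F_1$. Prescribe $\jmath$ at the real places, the reduction of a lattice in $V$ at the first $p$-adic place, and sums of distinct unramified characters at the others. We get a totally real field $F_2$ and a surjection $\bar r$ from $\sG_{F_2}$.

Let $E$ be the compositum of $\CK$ with the CM field cut out by $\nu\circ\bar r$, and put $\bar\rho=\bar r\otimes\bar\chi$. The character $d$, with prescribed restrictions to inertia above $p$, exists by \cite[Lemma 4.1.6]{CHT}. As $p\nmid n$, an unramified twist gives $V_v$ the determinant $d_v$. We obtain (1) by a solvable totally real base change which is split at $p$ and preserves (2), using \cite[Lemma 4.1.2]{CHT}.
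\end{proof}

\subsection{The deformation space}

All deformations have multiplier $\varepsilon^{1-n}\delta_{E/E^+}^n$ and determinant $d$. The relevant Galois module is $\ad^0$, the trace zero part of the adjoint. We impose no condition at $S_0$.

At $v\in S_1$, we order the characters of $\bar\rho_v$ and require the lift to preserve a flag lifting the resulting one. Let $\mathfrak b\subset\ad^0$ be the stabilizer of that flag. We have $H^0(\sG_v,\ad^0/\mathfrak b)=0$ and $H^2(\sG_v,\mathfrak b)=0$. So the lifted flag is unique and the condition is formally smooth. Its tangent space $\mathcal L_v$ has dimension $h^0(\sG_v,\ad^0)+n(n+1)/2-1$.

We also use places $q\nmid p$, split in $E/E^+$, with $\mathrm Nq\equiv2\pmod p$. We require $\bar\rho(\mathrm{Frob}_q)$ to be conjugate to a regular diagonal matrix on which exactly one root $\alpha$ takes the value $2$. Ramakrishna's condition at $q$ allows tame unipotent ramification in the root group of $\alpha$, with $\alpha(\mathrm{Frob}_q)=\mathrm Nq$ (see \cite[\S2.4]{CHT}). It is formally smooth and defines a component of the lifting ring. Its tangent space is
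\[
\mathcal L_q=H^1_{\mathrm{ur}}(\sG_q,\ker\alpha)\oplus H^1(\sG_q,\mathfrak g_\alpha),
\]
of dimension $h^0(\sG_q,\ad^0)$.

For a finite set $\CQ$ of such places, let $R$ be the ring of deformations that satisfy these conditions and are unramified elsewhere. Let $R^\square$ be obtained from $R$ by adding $\mathrm{PGL}_n$-framings at $S_0$. Let $R^{\mathrm{loc}}$ be the completed tensor product of the fixed determinant lifting rings at $S_0$.

\begin{prop}\label{smooth}
For a suitable $\CQ$, the ring $R^\square$ is a power series ring over $R^{\mathrm{loc}}$ in $(n-1)|S_1|-\mathsf f\,|S_0|$ variables.
\end{prop}

\begin{proof}
Let $\Sel\subset H^1(\sG_{E^+},\ad^0)$ be defined by the zero condition at $S_0$, by $\mathcal L_v$ at $S_1\cup\CQ$, and by the unramified condition elsewhere. Let $\Sel^*\subset H^1(\sG_{E^+},\ad^0(1))$ be the dual Selmer group. The Greenberg--Wiles formula gives
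\begin{equation}\label{gw}
\dim\Sel-\dim\Sel^*=(n-1)|S_1|-\sum_{v\in S_0}\big(\mathsf f+h^0(\sG_v,\ad^0)\big)>0.
\end{equation}

Suppose $0\neq\psi\in\Sel^*$, and choose $0\neq\phi\in\Sel$. Let $M$ be the extension of $E$ cut out by $\ad\,\bar\rho$ and $\bar\varepsilon$. Since $p\geqslant7$ and $p\nmid n$, we have $H^1(\mathrm{SL}_n(k),\ad^0)=0$ by \cite{CPS}. So $\phi$ and $\psi$ are nonzero on $\sG_M$. By Lemma \ref{resid}(2), the modules $\ad^0$ and $\ad^0(1)$ are irreducible over $\mathbb F_p$ and not isomorphic. Hence $(\phi,\psi)$ maps $\sG_M$ onto $\ad^0\oplus\ad^0(1)$.

Chebotarev's theorem now gives a new place $q$ as above with $\phi_q\notin\mathcal L_q$ and $\psi_q\notin\mathcal L_q^\perp$. Imposing $\mathcal L_q\cap H^1_{\mathrm{ur}}$ at $q$ lowers $\dim\Sel$ by one, so it leaves $\Sel^*$ unchanged. Relaxing this condition to $\mathcal L_q$ then removes $\psi$. By induction we reach $\Sel^*=0$.

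By Poitou--Tate duality, global obstructions are then detected locally, and the global $H^1$ surjects onto $\bigoplus_{S_0}H^1(\sG_v,\ad^0)\oplus\bigoplus_{S_1\cup\CQ}H^1(\sG_v,\ad^0)/\mathcal L_v$. As the conditions at $S_1\cup\CQ$ are formally smooth, so is $R^{\mathrm{loc}}\to R^\square$. Its relative dimension is $\dim\Sel+\sum_{S_0}h^0(\sG_v,\ad^0)$, which is computed by \eqref{gw}.
\end{proof}

Fix such a $\CQ$. The conclusion is unaffected by later enlargements of $L$. Let $\fX$ be the rigid generic fibre of $R$, and write $\rho_y$ for the representation at $y\in\fX$. By the proposition, \emph{there is a point $x\in\fX$ with $\rho_{x,v}\cong V_v$ for all $v\in S_0$.}

The restrictions to inertia of the diagonal characters at $S_1$ define a weight map $\fX\to\CW$. Here $\CW$ is the generic fibre of a power series ring $\Lambda_\CW$ in $(n-1)|S_1|$ variables. A weight is \emph{classical} if at each $v\in S_1$ it equals $(\varepsilon^{h_1},\dots,\varepsilon^{h_n})$ for integers with $h_i-h_{i+1}\geqslant2$. Points of classical weight are ordinary and crystalline at $S_1$.

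Let $\CC=(\CC_v)_{v\in S_0}$ be a tuple of geometrically irreducible components of potentially semistable lifting rings, with regular weights and determinants $d_v$. It cuts out a quotient $R_\CC$ of $R$ and a subspace $\fX_\CC\subset\fX$. We have $\dim\CC_v=n^2-1+\mathsf f$ by \cite[Theorem 3.3.4]{Kis08}. So Proposition \ref{smooth} shows that
\begin{equation}\label{dim}
\fX_\CC\text{ is irreducible and }\dim\fX_\CC=\dim\CW.
\end{equation}

\section{The cuspidal case}\label{s:cusp}

\subsection{Potentially crystalline points}

Let $E'/E$ be a CM extension linearly disjoint from the field cut out by $\bar\rho$ and $\bar\varepsilon$. We call $y\in\fX$ \emph{automorphic over $E'$} if $\rho_y|_{\sG_{E'}}$ comes from a regular algebraic conjugate self-dual cuspidal representation $\pi_y$ of $\GL_n(\BA_{E'})$. We use local-global compatibility at all places \cite{Car}.

Since $p\geqslant2n+2$, $\zeta_p\notin E'$ and $\bar\rho|_{\sG_{E'(\zeta_p)}}$ is irreducible, the following results of \cite{BLGGT} apply. In them, \emph{good} means regular and potentially diagonalizable above $p$.
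\begin{itemize}
\item Given local lifts at $S_0\cup S_1\cup\CQ$, good above $p$, there is a polarized lift of $\bar\rho$, unramified elsewhere, which lies on a common component with each of them (Theorem 4.3.1).
\item A good polarized lift is automorphic over some such $E'$, Galois over $E^+$ (Theorem 4.5.1).
\item If one good polarized lift is automorphic over $E'$, then all are (Theorem 4.2.1).
\item Automorphy passes up and down solvable Galois extensions of such fields (Lemma 2.2.2).
\end{itemize}
By Proposition \ref{pd}, good means regular and potentially crystalline.

\begin{prop}\label{dense}
There is a field $E_2$ as above, Galois over $E^+$, over which every $V_v$ is semistable, with the following property. For every tuple $\CC$ of potentially crystalline components, the points of classical weight in $\fX_\CC$ are automorphic over $E_2$ and are Zariski dense in $\fX_\CC$.
\end{prop}

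\begin{proof}
First, $\fX_\CC$ has a point $y_0$ of classical weight. Apply the first result above to points of the $\CC_v$, to lifts of classical weight at $S_1$, and to ramified lifts satisfying Ramakrishna's condition at $\CQ$. Each of these lies on a single component. At $S_1$ this component consists of lifts preserving the flag, because the crystalline lifts that do so form a closed smooth locus of full dimension. So the global lift satisfies our local conditions. Its determinant differs from $d$ by an unramified, residually trivial character. As $p\nmid n$, a twist corrects this without changing the components.

There is at least one tuple $\CC$, by Lemma \ref{open} and Proposition \ref{approx}. Choose $E_2$ over which its point $y_0$ is automorphic, and enlarge it by a solvable extension so that the $V_v$ become semistable. Then all points of classical weight in all the $\fX_\CC$ are automorphic over $E_2$.

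The points of $\fX_\CC$ with the weight of $y_0$ give cuspidal representations of fixed weight and bounded level. Restriction to $\sG_{E_2}$ is a finite map of deformation spaces \cite[Lemma 1.2.3]{BLGGT}. So there are finitely many such points. By \eqref{dim}, the weight map is finite and surjective from a neighbourhood of $y_0$ to a neighbourhood of its image. Classical weights are Zariski dense in the latter, and $\fX_\CC$ is irreducible.
\end{proof}

If $V$ is cuspidal, this already puts $x$ in the closure of automorphic points of its own type.

\subsection{Ordinary parts}

The next lemma is a form of Hida theory, and we use it twice. Let $E'\subset E_2$ be a CM field containing $E$. Let $G_1=\prod_w\GL_n(E'_w)$, over the places $w$ above $S_1$. Let $T$ be its diagonal torus, $T_0$ the maximal compact subgroup of $T$, and $N_0$ the group of integral upper unipotent matrices. The monoid $T^+=\{t\in T:tN_0t^{-1}\subset N_0\}$ acts on $N_0$-invariants by
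\[
e\longmapsto\sum_{g\in N_0/tN_0t^{-1}}gte.
\]
Given characters $\eta=(\eta_{w,i})$ of the groups $E_w'^\times$, an \emph{$\eta$-eigenvector} is an $N_0$-invariant vector on which $T^+$ acts by $\prod_w(\eta_{w,1},\eta_{w,2}\varepsilon,\dots,\eta_{w,n}\varepsilon^{n-1})$.

Let $\BT$ be the spherical Hecke algebra over $\CO$ at the places of $E'$ above almost all primes split in $\CK$. Frobenius characteristic polynomials, and the diagonal characters at $S_1$ normalized as above, define a homomorphism $\BT[T]\to R$.

Let $\Pi$ be an admissible unitary Banach representation of $G_1$, with a commuting action of $\BT$ preserving the unit ball. For $y\in\fX$, let $\Pi[y]\subset\Pi^{N_0}\otimes_LL_y$ be the corresponding eigenspace for $\BT$ and $T^+$.

\begin{lemm}\label{hida}
Let $\Sigma$ be a set of points of $\fX$, and $R_\Sigma$ the reduced quotient of $R$ defining its Zariski closure. Suppose given nonzero subspaces $H_y\subset\Pi[y]$ for $y\in\Sigma$. Let $\CP\subset\Pi$ be the smallest closed subspace with $H_y\subset\CP\otimes L_y$ for all $y$.
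\begin{enumerate}
\item The closure $R'$ of the image of $\BT[T]$ in $R_\Sigma$ acts on $\CP$, and it contains the traces of $\sG_{E'}$.
\item $R_\Sigma$ is finite over $\Lambda_\CW$.
\item For every point $y$ of $R_\Sigma[1/p]$, the space $\CP[y]$ is nonzero and finite-dimensional.
\end{enumerate}
\end{lemm}

\begin{proof}
The eigenvalues of $T^+$ on the $H_y$ are units. So $\CP$ lies in the ordinary part of $\Pi$, which is admissible over $T$ \cite[Theorem 3.4.8]{Em10}. Hence the dual $\mathcal N$ of the unit ball of $\CP$ is finitely generated over $\CO[[T_0]]$.

The image of $\BT[T]$ in $\mathrm{End}_{\CO[[T_0]]}\mathcal N$ has compact closure. This closure and $R'$ both inject continuously into $\prod_{y\in\Sigma}L_y$, with the same image. So $R'$ acts faithfully on $\mathcal N$, and $R'$ is finite over $\CO[[T_0]]$. It contains the traces by Chebotarev's theorem. Therefore $R_\Sigma$ is finite over $R'$, by \cite[Lemma 1.2.3]{BLGGT} and \cite[Lemma 2.1.12]{CHT}. The map $\CO[[T_0]]\to R$ factors through $\Lambda_\CW$, which gives (2). Finally, (3) is Nakayama's lemma for the faithful finite $R'$-module $\mathcal N$.
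\end{proof}

\section{The special case}\label{s:spe}

Let $\CC_v$ now be a potentially semistable component through $V_v$, so that $x\in\fX_\CC$.

\begin{theo}\label{spe}
The points of $\fX_\CC$ that have classical weight, are discrete at every $v\in S_0$, and are automorphic over $E_2$, are Zariski dense in $\mathrm{Spec}\,R_\CC[1/p]$.
\end{theo}

\subsection{Finite slope vectors}

Let $J$ be the definite unitary group of rank $n$ for $E_2/E_2^+$ which is quasi-split at all finite places. By \cite[Corollaire 5.3, Th\'eor\`eme 5.4]{Lab}, being automorphic over $E_2$ is the same as coming from $J$. For points of $\fX$ we can use one neat tame level, which is Iwahori above $\CQ$ and hyperspecial at inert places. Let $\widehat S$ be the space of continuous $p$-adic automorphic forms on $J$ of this level, localized at $\bar\rho$.

We extend the notation $T$, $N_0$ and $\eta$ to all places $w\mid\mathfrak u$ of $E_2$. We use four standard facts about the $N_0$-invariants of the locally analytic vectors $\widehat S^{\mathrm{an}}$.

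\begin{enumerate}
\item[(a)] Let $y$ be automorphic over $E_2$ and crystalline at all $w$. Let the $\eta_{w,i}$ be crystalline characters having the weights of $\rho_{y,w}$ in decreasing order, and its Frobenius eigenvalues in any order. Then the Hecke eigenspace of $y$ contains a locally algebraic $\eta$-eigenvector. This holds because $\pi_{y,w}$ is an irreducible unramified principal series.

\item[(b)] In a closed subspace of $(\widehat S^{\mathrm{an}})^{N_0}$ stable under $T^+$ and the Hecke algebra, the pairs $(y,\eta)$ having an eigenvector form a closed analytic set. Indeed, the finite slope part is essentially admissible \cite[Theorem 0.5 and \S3.2]{Em06a}; see also \cite[\S2.3]{Em06b}.

\item[(c)] If $(y,\eta)$ has an eigenvector in $\widehat S^{\mathrm{an}}$, then for all $w$ and $i$ there is a nonzero map
\[
\CR(\eta_{w,1}\cdots\eta_{w,i})\longrightarrow\textstyle\bigwedge^i\Drig(\rho_{y,w}).
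\]
This holds at the non-critical classical points, which are Zariski dense in the eigenvariety, and it extends by semicontinuity of $H^0$ (\cite[\S6.3]{KPX}, \cite{BHS}).

\item[(d)] Let $e$ be an $\eta$-eigenvector. Suppose that the $\sigma$-weight of $\eta_{w,i}/\eta_{w,i+1}$ is a positive integer $a$. Let $\mathsf y_{w,\sigma,i}$ be the corresponding simple lowering operator in the Lie algebra. Then $\mathsf y_{w,\sigma,i}^ae$ is zero or an $\eta'$-eigenvector, where $\eta'_{w,i}=\eta_{w,i}\sigma^{-a}$, $\eta'_{w,i+1}=\eta_{w,i+1}\sigma^a$, and the other characters are unchanged. This vector is the image of the singular vector of a Verma module.
\end{enumerate}

\begin{lemm}\label{comp}
In the situation of \textup{(d)}, suppose that $\rho_{y,w}$ is semistable. Suppose also that $\theta=\eta_{w,1}\cdots\eta_{w,i}$ is crystalline, that $\CR(\theta)$ is a saturated submodule of $\bigwedge^i\Drig(\rho_{y,w})$, and that its Frobenius eigenvalue is simple in $\bigwedge^iD_{\mathrm{st}}(\rho_{y,w})$. Then $\mathsf y_{w,\sigma,i}^ae=0$.
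\end{lemm}

\begin{proof}
Otherwise (c) and (d) give an injection of $\CR(\theta\sigma^{-a})=t_\sigma^{-a}\CR(\theta)$ into $\bigwedge^i\Drig(\rho_{y,w})$. By simplicity of the eigenvalue, its restriction to $\CR(\theta)$ is a nonzero multiple of the given inclusion. This contradicts saturation.
\end{proof}

\subsection{Proof of Theorem \ref{spe}}

Let $\Sigma_0$ be the set of points of $\fX_\CC$ that are discrete and non-critical at every $v\in S_0$. By Lemma \ref{open} and Proposition \ref{smooth}, it contains the closed points of a dense open subset of $\mathrm{Spec}\,R_\CC[1/p]$. For $w$ above $S_0$, let $a_{w,\sigma,i}$ be the gap between the $i$-th and $(i+1)$-st largest $\sigma$-weights on $\CC$.

\smallskip
\emph{Step 1: an eigenvector at each $y\in\Sigma_0$.} Define a parameter $\eta$ as follows. Above $S_1$, take the diagonal characters of $\rho_y$. Above $S_0$, where $\rho_{y,w}$ is semistable, take the crystalline characters with the weights in decreasing order, and with the Frobenius eigenvalues of $\Delta_1$, then those of $\Delta_2$, and so on.

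Let $\mathcal J\subset(\widehat S^{\mathrm{an}})^{N_0}$ be defined by the following conditions, for all $w$ above $S_0$, all $\sigma$, and all $i$ not divisible by $c$: the $i$-th simple coroot acts by $a_{w,\sigma,i}-1$, and $\mathsf y_{w,\sigma,i}^{a_{w,\sigma,i}}$ acts by zero. This subspace is closed and stable under $T^+$ and the Hecke algebra. We claim that it has an eigenvector for $(y,\eta)$.

By Propositions \ref{approx} and \ref{smooth}, $y$ is a limit of points $y_j\in\fX_{\CC_j}$, where the $\CC_j$ are tuples of potentially crystalline components that become crystalline over $E_2$. The weight gaps inside the blocks are the same on $\CC_j$ as on $\CC$. Consider the finite flat cover of $\fX_{\CC_j}$ which orders the Frobenius eigenvalues at each $w$ above $S_0$. On it, the parameter described in (a) is an analytic function, where above $S_1$ we take the diagonal characters. By (a), it has an eigenvector in $\mathcal J$ above each point of classical weight. These points are dense by Proposition \ref{dense}, so by (b) this holds everywhere on the cover.

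In particular $\mathcal J$ has an eigenvector for $(y_j,\eta^{(j)})$, where above $S_0$ the parameter $\eta^{(j)}$ is $\eta$ twisted on the $i$-th block by $\chi_{i,j}$ composed with the norm. These pairs tend to $(y,\eta)$. By (b) again, there is an eigenvector $e\in\mathcal J$ for $(y,\eta)$.

\smallskip
\emph{Step 2: algebraicity above $S_0$.} Let $w$ be above $S_0$ and $i=lc$ with $0<l<r$. By non-criticality, $\CR(\eta_{w,1}\cdots\eta_{w,i})$ is the restriction of $\det D_l$, which is saturated. Its Frobenius eigenvalue is the only one of smallest slope in $\bigwedge^iD_{\mathrm{st}}$. So Lemma \ref{comp} applies.

Together with the definition of $\mathcal J$, this shows that $\mathsf y_{w,\sigma,i}^{a_{w,\sigma,i}}e=0$ for \emph{every} $i$. Hence $e$ generates, under the Lie algebra above $S_0$, a finite-dimensional representation $W$ independent of $y$. So $e$ is the tensor product of a highest weight vector of $W$ with a vector that is smooth above $S_0$. The latter is fixed by the factor of $T_0N_0$ above $S_0$, and it is an eigenvector of $T^+$ with nonzero eigenvalues. It is therefore fixed by the Iwahori subgroup $\mathrm{Iw}$ above $S_0$.

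\smallskip
\emph{Step 3: finiteness over weight space.} The representation $\Pi=\Hom_{\mathrm{Iw}}(W,\widehat S)$ of $G_1$ is admissible and unitary. By Step 2, $\Pi[y]\neq0$ for all $y\in\Sigma_0$. By Lemma \ref{hida}(2), $R_{\Sigma_0}$ is finite over $\Lambda_\CW$. It dominates $\Lambda_\CW$ by \eqref{dim}. So the points of classical weight in $\Sigma_0$ are Zariski dense.

\smallskip
\emph{Step 4: automorphy.} At such a point $\rho_y$ is ordinary and crystalline above $S_1$. So Lemma \ref{comp} applies at those places as well, for every $i$. Thus $e$ is locally algebraic at all places above $p$. It is therefore a classical form on $J$, and $y$ is automorphic over $E_2$. \qed

\section{Uniformization}\label{s:unif}

Let $E_1^+\subset E_2^+$ be the fixed field of a decomposition group of $E_2^+/E^+$ above $v_0$, and put $E_1=E_1^+\CK$. The extension $E_2/E_1$ is solvable. The field $E_1$ has a place above $v_0$ with completion $F$, which we again call $v_0$.

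Let $\Sigma$ be the set of points in Theorem \ref{spe}. Each $y\in\Sigma$ is automorphic over $E_1$, and $\pi_{y,v_0}$ is an unramified twist of the discrete series attached to $V$. Away from the places above $S_1$, the weight of $\pi_y$ is fixed and its conductor is bounded.

\subsection{Shimura varieties}

Let $\widetilde G/\Q$ be the unitary similitude group of \cite[\S I.7]{HT} for $E_1$, attached to a division algebra which has invariants $\pm1/n$ at $v_0$ and $v_0^c$ and is split elsewhere. Its signature is $(1,n-1)$ at one real place and $(0,n)$ at the others, and it is quasi-split at the primes not split in $\CK$. The parity condition for its existence holds because $[E_1^+:\Q]$ is even. We have
\[
\widetilde G(\BA_f)=D^\times\times G',\qquad G'=\Qp^\times\times\prod_{w\mid\mathfrak u,\ w\neq v_0}\GL_n(E_{1,w})\times\widetilde G(\BA_f^p).
\]
Let $K\subset G'$ be a neat level whose first factor is $\Z_p^\times$. Let $X_K$ be the Shimura variety of level $U_mK$. It is smooth and projective of dimension $n-1$ over $E_1$. By \cite[Theorems 6.36 and 6.50]{RZ} (see also \cite{Var}), there are Hecke equivariant isomorphisms over $\breve F$
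\begin{equation}\label{unif}
X_K^{\mathrm{an}}\cong\widetilde J(\Q)\backslash\big(\breve M_m\times G'/K\big).
\end{equation}
Here $\widetilde J$ is the similitude group of the definite unitary group $J_1$ for $E_1/E_1^+$ that is quasi-split at all finite places, and $\widetilde J(\BA_f)=\GL_n(F)\times G'$.

Thus $X_K^{\mathrm{an}}$ is a finite union of quotients of $M_m$ by discrete groups acting freely. Each element of $\widetilde J(\BA_f)$ defines maps $M_m\to X_K^{\mathrm{an}}$, compatible in $K$. We call these maps \emph{sheets}.

From now on $G_1$ refers to $E_1$. We fix the level outside $G_1$, small enough for all $y\in\Sigma$, and let the level $K_1\subset G_1$ vary. The weight of $\pi_y$ gives an algebraic representation $\xi\otimes W_0\otimes W_y$ of $\widetilde G$, trivial on the factor $\Qp^\times$. Here $\xi$ is the factor at $v_0$, $W_0$ is the factor at the other places above $S_0$, and $W_y$ is the factor above $S_1$. Let $\BL$ be the local system attached to $\xi\otimes W_0$, and $\BL_y$ the one attached to $\xi\otimes W_0\otimes W_y$. On each sheet, both become direct sums of copies of $\BV_\xi$.

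\begin{lemm}\label{classes}
For $y\in\Sigma$, the Hecke eigenspace of $y$ in $\varinjlim_{K_1}H^{n-1}(X_{K_1,\bar E_1},\BL_y)$ contains $\pi_{y,1}\otimes r_y$. Here $\pi_{y,1}$ is the component of $\pi_y$ at $G_1$, and $r_y$ is an irreducible representation of $\sG_{E_1}$ with $r_y|_{I_F}\cong\rho_y^\natural|_{I_F}$. The operation $\natural$ is a Tate twist, possibly composed with duality, and depends only on normalizations.
\end{lemm}

\begin{proof}
Descend $\pi_y$ to an eigenform on $J_1$, by \cite{Lab}. The double coset space of $J_1$ embeds in that of $\widetilde J$, because a positive rational similitude factor that is a unit everywhere equals $1$. Extension by zero gives an eigenform on $\widetilde J$ of the fixed level, whose component at $v_0$ is square-integrable.

For a prime $\ell'\neq p$, the Hochschild--Serre spectral sequence of \eqref{unif} (see \cite{Har}) computes the $\ell'$-adic cohomology from the complexes $R\Hom_{\GL_n(F)}(R\Gamma_c(\breve M_{m,C}),\pi_{v_0})$. For square-integrable $\pi_{v_0}$, this complex realizes the $U_m$-invariants of the Jacquet--Langlands transfer, tensored with the Langlands parameter \cite[Th\'eor\`eme A]{Dat}. So it is nonzero. By comparison with Betti cohomology, our eigensystem occurs in $p$-adic cohomology too, with component $\pi_{y,1}$ at $G_1$.

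By \cite{Kot} and \cite[\S\S VI.2, VII.1]{HT}, it occurs only in degree $n-1$. Its irreducible Galois constituents are of the form $\rho_y^\natural\otimes\psi$. Here $\psi$ is a character of $\sG_\CK$ whose component at $\mathfrak u$ is given by the action of the factor $\Qp^\times$. That component is unramified, by our choice of level and weight.
\end{proof}

The hypotheses on $V$ and $m$ are stable under duality and Tate twists. So we may assume that Section \ref{s:glob} was applied to the representation $V'$ with $V'^\natural=V$. Then $\rho_x^\natural|_{I_F}\cong V|_{I_F}$ at $v_0$.

\subsection{Pull-back to the tower}

Let $X_\infty=\varprojlim_{K_1}X_{K_1}$, and let $\BL^+$ be a lattice in $\BL$ coming from a lattice in $\xi\otimes W_0$. The groups $\widetilde H^i=H^i_{\pet}(X_{\infty,C},\BL^+)[1/p]$ are completed cohomology groups. They are admissible unitary Banach representations of $G_1$, and the integral groups have bounded torsion \cite[\S2.1]{Em06b}. Each sheet gives an $I_F$-equivariant map
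\[
\widetilde H^{n-1}\longrightarrow H^{n-1}_{\et}(M_{m,C},\BV_\xi)\otimes W_0.
\]

\begin{prop}\label{survive}
Let $H$ be a finite-dimensional $I_F$-stable subspace of $\widetilde H^{n-1}$, or of $H^{n-1}(X_{K_1,C},\BL_y)$. If $H$ has $n$ distinct Hodge--Tate weights at some embedding, then its pull-back to some sheet is nonzero.
\end{prop}

\begin{proof}
We treat $\widetilde H^{n-1}$. The other case is the same argument for a trivial tower. Fix an embedding $\iota\colon L\to C$ inducing the given one, and a finite extension $F'$ of $\breve F$ containing $\iota(L)$. Fix $K_1$ and write $X=X_{K_1}$. Let $\mathrm{DR}$ be the filtered de Rham complex on $X_{F'}$ of the $\iota$-component of $\BL$.

The graded complex $\mathrm{gr}\,\mathrm{DR}$ is a complex of vector bundles with linear differentials. It can be computed on the sheets. There the connection is trivial, and the filtration is pulled back along the \'etale period map $M_m\to\mathbb P^{n-1}$. So the fibres of $\mathrm{gr}\,\mathrm{DR}$ are sums of copies of the Chevalley--Eilenberg complex of $\mathfrak n$ acting on one irreducible representation of $\GL_n$. Here $\mathfrak n$ is the nilradical of the parabolic of type $(1,n-1)$. By Kostant's theorem, each cohomology group of this complex is irreducible under the Levi subgroup. Hence, for $0\leqslant a\leqslant n-1$, the $a$-th cohomology sheaf of $\mathrm{gr}\,\mathrm{DR}$ is a vector bundle $\mathcal V_a$ lying in a single graded degree $j_a$.

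Cover $X$ by finitely many affinoids $U$ that lift to sheets. The preimage of $U$ in $X_\infty$ is then $U\times K_1$. Let $\check C_j$ be the \v Cech complex of continuous sections of $\mathrm{gr}^j\mathrm{DR}$ for the induced cover of $X_\infty$. It is a complex of Banach spaces over $F'$. Apply the primitive comparison theorem modulo each power of $p$ at each level, and then the Poincar\'e lemma \cite[Theorem 5.1, Corollary 6.13, Proposition 6.16]{Sch13}. This gives Galois equivariant isomorphisms
\[
\widetilde H^i\wot_{L,\iota}C\cong H^i_{\pet}\big(X_{\infty,C},\BL\otimes_{L,\iota}\widehat\CO\big)\cong\bigoplus_jH^i(\check C_j\wot_{F'}C)(-j).
\]
They remain valid after taking the product of $X_\infty$ with a profinite set, so they are isomorphisms of condensed groups. The left side is a Banach space. Hence the differentials of $\check C_j$ have closed image, and the $j$-th summand is $H^i(\check C_j)\wot_{F'}C(-j)$. By Tate's theorem it has the single Hodge--Tate weight $-j$. It vanishes unless $j$ is one of the $j_a$.

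Since $H$ has $n$ distinct weights, the $j_a$ are distinct, and $H\otimes_\iota C$ has a nonzero component in the summand $j=j_{n-1}$. For this $j$, the complex $\mathrm{gr}^j\mathrm{DR}$ is quasi-isomorphic to $\mathcal V_{n-1}$ placed in degree $n-1$. So for $i=n-1$ the summand consists of global sections of $\mathcal V_{n-1}$ on $X_{\infty,C}$. A nonzero section is nonzero on some $U\times\{g\}$, and $U\times\{g\}$ lies in a sheet. The comparison map commutes with restriction, so $H$ has nonzero pull-back to that sheet.
\end{proof}

\section{End of the proof}\label{s:end}

Let $y\in\Sigma$. The local system attached to $W_y$ is trivial on $X_\infty$. So Lemma \ref{classes} gives a $G_1\times\sG_{E_1}$-equivariant map
\[
(\pi_{y,1}\otimes W_y^\vee)\otimes r_y\longrightarrow\widetilde H^{n-1}\otimes L_y.
\]
The sheets factor through $X_\infty$, so this map is nonzero by Proposition \ref{survive} at finite level. Its source is irreducible, so it is injective. As in (a) of Section \ref{s:spe}, the representation $\pi_{y,1}\otimes W_y^\vee$ contains an eigenvector for the diagonal characters of $\rho_y$. We obtain a subspace $H_y\subset\widetilde H^{n-1}[y]$ isomorphic to $r_y$.

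Apply Lemma \ref{hida} to $\Pi=\widetilde H^{n-1}$ and these $H_y$. The space $\CP$ is stable under $I_F$. By Theorem \ref{spe}, $x$ is a point of $R_\Sigma[1/p]$. So $\CP[x]$ is a nonzero finite-dimensional representation of $I_F$.

We identify its constituents. First, $V|_{I_F}$ is absolutely irreducible. Indeed it is semisimple, and its isotypic components are permuted transitively by Frobenius. So all its constituents have the same Hodge--Tate weights, and regularity leaves room for only one.

For $a\in\CO[I_F]$, let $P_a$ be the characteristic polynomial of $a$ on $\rho^\natural$, where $\rho$ is the universal representation over $R_\Sigma$. Its coefficients lie in $R'$, by Lemma \ref{hida}(1). The operator $P_a(a)$ kills every $H_y$, by the Cayley--Hamilton theorem. Hence it kills $\CP$, and also $\CP[x]$. Suppose that $\CP[x]$ had an irreducible subrepresentation $V_1\not\cong V|_{I_F}$. By the density theorem, some $a$ would act as zero on $V$ and as a nonzero scalar on $V_1$. Then $P_a(a)=a^n$ would be nonzero on $V_1$, a contradiction. So $V|_{I_F}$ embeds in $\widetilde H^{n-1}$.

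By Proposition \ref{survive}, this copy of $V$ has nonzero pull-back to some sheet. Composing with a linear form on $W_0$, we get a nonzero $I_F$-equivariant map
\[
V\longrightarrow H^{n-1}_{\et}(M_{m,C},\BV_\xi).
\]
Let $V^+\subset V$ be a $\sG_F$-stable lattice. After scaling, the map above comes from an $I_F$-equivariant map $V^+\to H^{n-1}_{\pet}(M_{m,C},\BV_\xi^+)$, because it factors through $\widetilde H^{n-1}$, whose integral version has bounded torsion. Finally,
\[
H^{n-1}_{\pet}(\breve M_{m,C},\BV_\xi^+)=\prod_{\Z}H^{n-1}_{\pet}(M_{m,C},\BV_\xi^+)=\mathrm{Ind}_{I_F}^{\sW_F}H^{n-1}_{\pet}(M_{m,C},\BV_\xi^+).
\]
Frobenius reciprocity gives a nonzero $\sW_F$-equivariant map $V\to H^{n-1}_{\et}(\breve M_{m,C},\BV_\xi)$. This proves Theorem \ref{main}. \qed

\end{document}
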